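# Dynamic feedback linearizability does not imply flatness, and the order of flat outputs is unbounded

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a polynomial system with four states and two inputs that is linearizable by regular dynamic feedback near an equilibrium but is nowhere flat. We also give flat systems with three states and two inputs whose flat outputs need arbitrarily many derivatives of the inputs. The second family disproves a conjecture of Avanessoff and Pomet. Both proofs study the highest derivatives in an unknown parametrization of the system.

## 1. Problems and results

A smooth system $\dot\xi=f(\xi,u)$ with $m$ inputs is *flat* [7] if, on some nonempty open set of jets, there are $m$ functions $\eta=\varphi(\xi,u,\dots,u^{(q)})$ such that $\xi$ and $u$ are functions of $\eta$ and finitely many of its derivatives. We call $\eta$ a *flat output* and $q\ge0$ its *input order*.

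The system is *dynamic feedback linearizable* if some regular dynamic compensator makes it static feedback linearizable. Regular means that the compensator has $m$ inputs and that trajectories of the system lift locally to the closed loop [4]. Flat systems are those for which the compensator can be chosen endogenous.

Two questions go back to the beginnings of the theory [8, 12].

**Question 1. Is every dynamic feedback linearizable system flat?**

The answer is yes for one input [2], and the general statement is a standing conjecture (see [5]). Ollivier [14] disproved the related differential Lüroth theorem in two variables, but that result concerns rational generation rather than local flatness. Affirmative answers have been announced in [3] and, for two inputs, in the preprint [15, Theorem 2]. Theorem 1 below contradicts these announcements. I do not analyse their arguments; the counterexample has a short, self-contained proof.

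**Question 2. Does every flat system have a flat output whose input order is bounded in terms of the numbers of states and inputs?**

A linear bound was suggested in [12]. The best lower bound I know is due to Gstöttner, Kolar and Schöberl [9], who found a system requiring $q\ge1$ and left $q\ge2$ open. For two inputs, flatness is equivalent to linearizability by successive one-fold prolongations, with no known bound on their number [13].

In the smallest open case, control-affine systems with four states and two inputs, Pomet [16] characterized flatness with $q=0$. Avanessoff and Pomet [1] conjectured that the remaining systems have no parametrization at all, and excluded parametrizations of low order.

We answer both questions in the negative.

**Theorem 1.** *The system*
$$
\dot x=p,\quad \dot p=u,\quad \dot y=v,\quad
\dot z=2uv+3\big[(yp-xv)^2-p^2-v^2\big]+x^6+y^6-2 \tag{1}
$$
*is linearizable by a regular compensator of dimension four near the equilibrium $(x,p,y,z)=(1,0,1,0)$. It is not flat on any open set, even if flat outputs may depend explicitly on time. The same holds after adjoining any number of independent integrators.*

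Thus Question 1 has a negative answer for every $m\ge2$.

**Theorem 2.** *For $\nu\in\mathbb R$ let $P_\nu$ be the system*
$$
\dot x=\nu u-(\nu+1)v,\qquad \dot y=z(u-v),\qquad \dot z=uv .
$$

*(a) If $\nu\in\mathbb Z$, then $P_\nu$ is flat near every point of an open dense set of jets. For $\nu\ge1$ it has a flat output of input order at most $2\nu$, and every flat output, on any open set, has input order at least $2\nu-1$.*

*(b) If $2\nu\notin\mathbb Z$, then $P_\nu$ is not flat on any open set.*

I do not decide the case $\nu\in\frac12+\mathbb Z$.

The set of $\nu$ for which $P_\nu$ is flat is infinite and discrete, so it is not semialgebraic. By the Tarski–Seidenberg theorem, no fixed semialgebraic condition on a finite jet of $f$ characterizes flatness, even with three states and two inputs. Section 4 shows that $\nu=1$ disproves the conjecture of [1].

**Method.** Our elimination step resembles the steps of Liu's infinite zero structure algorithm [11, Chapter 3], a descendant of Singh's algorithm [18]. Each step differentiates the outputs and subtracts state-dependent multiples of the independent rows to remove the inputs. Liu's level-by-level design is then governed by *which variables these multipliers depend on*.

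We apply a similar step to the chains of integrators of a hypothetical flat output, taking the plant's state as the output. For system (1), the multiplier must solve a Riccati equation, and no function of the plant's variables does. For $P_\nu$, the multiplier is forced to vanish, which leaves only two ways to descend one level.

The study of the highest derivatives in a parametrization goes back to Hilbert [10] and underlies the ruled manifold criterion [17, 19]. The use of $x$ as a coordinate in Section 2 follows [1].

## 2. The elimination step

All arguments are local and smooth. We freely pass to smaller nonempty open sets, so that ranks are constant and each function under discussion is either identically zero or nowhere zero. Auxiliary letters are reused between sections.

Let $\eta,\dot\eta,\dots$ be independent jet variables, with the dot denoting the total derivative. Write $\partial_i g$ for the gradient of $g$ with respect to $\eta^{(i)}$. The *order* of $g$ is the largest $i$ with $\partial_i g\neq0$, or $-1$ if there is none. The order of a tuple is the maximum of the orders of its entries.

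If $g$ has order at most $i\ge0$, then
$$
\dot g\text{ is affine in }\eta^{(i+1)},\qquad \partial_{i+1}\dot g=\partial_i g. \tag{2}
$$
When $\eta$ is a flat output, functions of its jets are the same as functions of the state and the jets of the inputs.

Let $x$ have order $n\ge0$, and put $s=\partial_nx\ne0$. Let $\ell=(\eta,\dots,\eta^{(n-1)})$, with $t$ included if explicit time dependence is allowed. Let $\mathcal A$ be the algebra of functions of $(x,\ell)$. For $g\in\mathcal A$ define
$$
g'=\frac{\partial g}{\partial x},\qquad g^\circ=\dot g-g'\dot x,\qquad
g^\flat=\frac{\partial g}{\partial\eta^{(n-1)}}\Big|_{x\text{ fixed}},
$$
with $g^\flat=0$ if $n=0$. In the notation of [11], $g'$ is the multiplier $P$ and $g^\circ$ is the next output $\Theta$. The operations $'$ and $\flat$ commute.

**Lemma 3.** *A function $g$ of order at most $n$ belongs to $\mathcal A$ if and only if $\partial_ng$ is proportional to $s$. In that case $\partial_ng=g's$, and $g^\circ$ has order at most $n$. If also $g^\circ\in\mathcal A$, then*
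$$
g^\flat=\big((g^\circ)'-(g')^\circ\big)s. \tag{3}
$$

*Proof.* For the first statement, use $x$ as a coordinate in place of one component of $\eta^{(n)}$. Next, $g^\circ=\sum_i g_{\ell_i}\dot\ell_i$ has order at most $n$. Differentiating this sum gives $\partial_n(g^\circ)=(g')^\circ s+g^\flat$. ∎

## 3. Proof of Theorem 1

System (1) is the single equation
$$
\dot z=2\dot y\ddot x+3\big[(y\dot x-x\dot y)^2-\dot x^2-\dot y^2\big]+V,\qquad V=x^6+y^6-2. \tag{4}
$$
It has the invertible symmetry $(x,y,z)\mapsto(y,-x,z-2\dot x\dot y)$.

For any function $r$, put
$$
k=y-rx,\qquad \kappa=\dot y-r\dot x=x\dot r+\dot k,\qquad R=k^2-1-r^2,\qquad z_1=z-r\dot x^2-2\kappa\dot x .
$$
Since $y\dot x-x\dot y=k\dot x-x\kappa$, equation (4) becomes
$$
\dot z_1=(3R-\dot r)\dot x^2-2\dot\kappa\dot x-6(kx+r)\kappa\dot x+3(x^2-1)\kappa^2+V. \tag{5}
$$

### 3.1 The linearizing compensator

Take compensator states $r,k_1,k_2,k_3$ and inputs $u,\bar v$. With $k=y-rx$, set
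$$
\dot r=R,\qquad \dot k_1=k_2,\qquad \dot k_2=k_3,\qquad \dot k_3=\bar v,\qquad v=rp+Rx+k_1 .
$$
Then $\dot k=k_1$. The compensator is regular: to lift a trajectory of (1), solve $\dot r=R$ and put $k_i=k^{(i)}$ and $\bar v=k^{(4)}$.

Now $\kappa=Rx+k_1$, so the $\dot x^2$ terms in (5) cancel:
$$
\dot z_1=-B(x)\dot x+3(x^2-1)\kappa^2+V,\qquad B(x)=2(\dot Rx+k_2)+6(kx+r)(Rx+k_1).
$$
Here $\dot R=2kk_1-2rR$. Put $h=z_1+\int_0^xB$, integrating the polynomial $B$ with its coefficients held fixed. Then
$$
\dot h=H(x,r,k,k_1,k_2)+2k_3x
$$
for a polynomial $H$. At $r=0$, $k=1$, $k_i=0$, both $\kappa$ and the time derivatives of the coefficients of $B$ vanish. There $\dot h=x^6-1$, so $\partial\dot h/\partial x=6$ at $x=1$.

In the coordinates $(r,k,k_1,k_2,k_3,h,x,p)$ the closed loop reads
$$
\dot r=k^2-1-r^2,\qquad k^{(4)}=\bar v,\qquad \dot h=H+2k_3x,\qquad \ddot x=u .
$$
Near the equilibrium, $(r,\dot r)$ determines $k$, and $\dot h$ then determines $x$. Thus **this four-dimensional compensator makes the system flat**, with flat output $(r,h)$.

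To reach a static feedback linearizable system, add one integrator $\bar v=k_4$, $\dot k_4=\tilde v$. (The dimension four in Theorem 1 excludes this final prolongation; with it, the compensator has five states.) The nine functions
$$
r,\dot r,\dots,r^{(5)},\ h,\dot h,\ddot h
$$
are then coordinates on the nine-dimensional state space, by the triangular form above. The map $(\tilde v,u)\mapsto(r^{(6)},h^{(3)})$ is affine and triangular. Its diagonal entries $2k$ and $\partial\dot h/\partial x$ equal $2$ and $6$ at the equilibrium. Hence a static feedback turns the closed loop into two chains of integrators, of lengths $6$ and $3$.

### 3.2 Every parametrization solves the Riccati equation

**Proposition 4.** *Let $x,y,z$ be functions of $t$ and the jets of any finite number of free variables. Suppose they satisfy (4) and that $(x,y)$ has order $n\ge0$. After possibly applying the symmetry, there is a function $r$ of these variables with*
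$$
\dot r=(y-rx)^2-1-r^2. \tag{6}
$$

*Proof.* **The multiplier.** By (2) and (4), $z$ has order at most $n+1$, and $\partial_{n+1}z=2\dot y\,\partial_nx$. Symmetry of the second derivatives of $z$ in $\eta^{(n+1)}$ shows that $\partial_nx$ and $\partial_ny$ are linearly dependent. Using the symmetry of (4), assume $s=\partial_nx\ne0$. Then $y\in\mathcal A$. Take $r=y'$, so that $\kappa=y^\circ$.

The right side of (5) has order at most $n+1$. Hence $z_1$ has order at most $n$, and that right side is affine in $\eta^{(n+1)}$.

Its cubic part is $-r'(s\cdot\eta^{(n+1)})^3$, so $r'=0$. Thus $r,k,R$ are functions of $\ell$, and $\dot r$ has order at most $n$. The vanishing of the quadratic part now gives $2\partial_n\kappa=(3R-\dot r)s$. So $\kappa\in\mathcal A$ and $2\kappa'=3R-\dot r$.

It follows that $a=\dot r$ and $b=\dot k=\kappa-xa$ lie in $\mathcal A$, and that
$$
xa'+b'=\tfrac32(R-a). \tag{7}
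$$
Substituting $\dot\kappa=\kappa'\dot x+\kappa^\circ$ in (5) shows that $z_1\in\mathcal A$, with
$$
z_1'=-2\kappa^\circ-6(kx+r)\kappa, \tag{8}
$$
$$
z_1^\circ=3(x^2-1)\kappa^2+x^6+(rx+k)^6-2. \tag{9}
$$

**Suppose that $a\ne R$.** By (7), $a'$ and $b'$ are not both zero. Let $T=a$ if $a'\neq0$, and $T=b$ otherwise.

Choose a component of $\eta^{(n)}$ on which $x$ depends, and freeze the other components. On this slice $(x,\ell)$ are coordinates. The functions $a$, $b$ and all entries of $\dot\ell$ are affine in the remaining component. They are therefore affine in $T$, with coefficients depending on $\ell$. So on the slice
$$
g^\circ=F_0g+T\,F_1g\qquad(g\in\mathcal A),
$$
where $F_0,F_1$ are vector fields in the variables $\ell$ alone.

*Case $a'=0$.* By (7), $T=b$ is affine in $x$, and so is $\kappa=xa+b$. By (8), $z_1$ is a polynomial in $x$ of degree at most $3$. Then $z_1^\circ$ has degree at most $4$. But the right side of (9) has leading term $(1+r^6)x^6$, a contradiction.

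*Case $a'\ne0$.* Write $b=b_0(\ell)-x_0(\ell)T$. Equation (7) reads $(x-x_0)T'=\frac32(R-T)$. Therefore
$$
T=R-C(\ell)|x-x_0|^{-3/2},\qquad \kappa=(x-x_0)T+b_0 .
$$
By (8), $z_1$ is a finite linear combination, with coefficients depending on $\ell$, of $\log|x-x_0|$ and powers $|x-x_0|^\alpha$ with $\alpha\le3$.

For fixed $\ell$, both sides of (9) are thus given by formulas analytic in $x$ on a half-line ending at $x_0$. They agree on an interval, hence on the whole half-line. As $|x|\to\infty$, $T$ is bounded and the left side is $O(|x|^3)$. The right side is asymptotic to $(1+r^6)x^6$, again a contradiction.

Hence $a=R$, which is (6). ∎

### 3.3 Non-flatness

If (1) were flat, the function $r$ of Proposition 4 would be a function of finitely many of the independent variables $t,z,x^{(i)},y^{(i)}$.

It cannot involve a derivative of $x$ or $y$ of order at least $2$. Otherwise $\dot r$ would involve a higher derivative that is absent from the right side of (6). For the same reason, it cannot involve the variables of any adjoined integrators. So $r=r(t,x,y,\dot x,\dot y,z)$.

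The coefficients of $\ddot y$ and $\ddot x$ in (6) give
$$
r_{\dot y}=0,\qquad r_{\dot x}+2\dot y\,r_z=0 .
$$
Differentiating the second equation in $\dot y$ gives $r_z=0$, and then $r_{\dot x}=0$. The coefficients of $\dot x$ and $\dot y$ in (6) now give $r_x=r_y=0$.

Thus $r=r(t)$. This is impossible, because the right side of (6) then depends on $y$ and the left side does not. Theorem 1 is proved. ∎

## 4. A Bäcklund chain

From now on, functions do not depend explicitly on time. For $\nu\ne0$, let $X_\nu$ be the control-affine system
$$
\dot y=z(\dot x+w),\qquad \dot z=w\big(\dot x+(\nu+1)w\big),
$$
with state $(x,y,z,w)$ and inputs $\dot x,\dot w$. There are three equivalences, each rational with rational inverse.

1. If $(x,y,z,u,v)$ solves $P_\nu$ and $\nu\neq0$, then $(x,\nu^2y,\nu z,v)$ solves $X_\nu$. The input $u$ is recovered from $\dot x$ and $v$.
2. If $(x,y,z,u,v)$ solves $P_\nu$, then $(x,-y,z,v,u)$ solves $P_{-1-\nu}$.
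3. If $(x,y,z,w)$ solves $X_\nu$, put $\Delta=-2\nu w^2/\dot w$ and
$$
\tilde x=x+\Delta,\qquad \tilde y=y+z\Delta+\tfrac12w\Delta^2,\qquad \tilde z=z+w\Delta . \tag{10}
$$
Using $\dot w\Delta=-2\nu w^2$, one finds $\dot{\tilde y}=\tilde z(\dot{\tilde x}+w)$ and $\dot{\tilde z}=w(\dot{\tilde x}+(1-\nu)w)$. So $(\tilde x,\tilde y,\tilde z,w)$ solves $X_{-\nu}$. The inverse is the same map with $-\nu$ in place of $\nu$.

The system $X_{-1}$ has the flat output $\eta_1=x$, $\eta_2=y-z^2/(2\dot x)$. Indeed,
$$
\dot\eta_2=z\dot x+\frac{z^2\ddot x}{2\dot x^2}
$$
generically determines $z$, and then $y$ and $w$ follow. Hence $P_0\cong P_{-1}\cong X_{-1}$ has a flat output of input order $0$.

For an integer $\nu\ge1$, the composite
$$
P_\nu\cong X_\nu\cong X_{-\nu}\cong P_{-\nu}\cong P_{\nu-1}
$$
expresses the new state and inputs using at most two derivatives of the old inputs. By induction, $P_\nu$ is generically flat with input order at most $2\nu$. Negative integers follow from equivalence 2.

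**The Avanessoff–Pomet conjecture.** Eliminating $w$ writes $X_\nu$ as
$$
\dot z=(\nu+1)\frac{\Lambda^2}{z^2}+\frac{\Lambda}{z}\,\dot x,\qquad \Lambda=\dot y-z\dot x .
$$
This belongs to the class studied in [1]. The one-form $\omega$ of [1, §2.3] is here a nonzero multiple of $(\nu+1)\,dy-\nu z\,dx$. The conjecture [1, §2.4] says that no parametrization exists when $d\omega\wedge\omega\ne0$. That inequality holds for $\nu\neq0,-1$, so every $X_\nu$ with $\nu$ a positive integer is a counterexample.

## 5. Every flat output follows the chain

**Proposition 5.** *Let $\nu\notin\{-1,0,\frac12\}$. Suppose the state of $X_\nu$ has order $n$ with respect to a flat output $\eta$. Then, under the equivalences above, the state of $X_{-\nu}$ or of $X_{-1-\nu}$ has order at most $n-1$ with respect to $\eta$.*

We first record an observation about $P_\nu$. Suppose its state has order $l$. Then $u$ and $v$ are affine in $\eta^{(l+1)}$, since they are linear combinations of $\dot x$ and $\dot y/z$. Their product $\dot z$ is also affine. Therefore
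$$
\text{one of }u,v\text{ has order at most }l. \tag{11}
$$

*Proof of Proposition 5.* Applying $\partial_{n+1}$ to the equations of $X_\nu$ gives
$$
\partial_ny=z\,\partial_nx,\qquad \partial_nz=w\,\partial_nx. \tag{12}
$$
If $\partial_nx=0$, then $(x,y,z)$ has order at most $n-1$, and $v=w$ has order $n$. By (11), $u$ has order at most $n-1$, and so does the state of $X_{-1-\nu}$.

Assume now that $s=\partial_nx\ne0$. By (12), $y\in\mathcal A$, $z=y'$ and $w=y''$. Let $y_i$ be the $i$th $x$-derivative of $y$, and put
$$
\lambda=y_3,\qquad \chi=y_4,\qquad \kappa=w^\circ,
$$
$$
\gamma=y^\circ=zw,\qquad \delta=z^\circ=(\nu+1)w^2,\qquad \rho=\delta-\gamma'=\nu w^2-z\lambda .
$$

### Step 1. A recursion between levels

We first claim:

> (∗) The $y_i^\circ$ cannot all be functions of $x$ and finitely many $y_j$.

Otherwise each time derivative $w^{(i)}$ would be a function of $\dot x,\dots,x^{(i)}$ and of functions of order at most $n$. The $2i+2$ independent functions $x,w,\dots,x^{(i)},w^{(i)}$ would then depend on $i+2n+2$ variables. This fails for $i>2n$.

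By (3), $y^\flat=-\rho s$ and $z^\flat=(\delta'-\kappa)s$. If $\rho=0$, then all $y_i^\flat$ vanish, and (3) gives $y_{i+1}^\circ=(y_i^\circ)'$ by induction. This contradicts (∗), so $\rho\ne0$.

Put $\mu=(\kappa-\delta')/\rho$. Then $(y^\flat)'=\mu y^\flat$. Since $y^\flat$ is nonzero and has entries in $\mathcal A$, both $\mu$ and $\kappa$ lie in $\mathcal A$.

Define $M_0=1$ and $M_{i+1}=M_i'+\mu M_i$. Induction using (3) gives
$$
y_i^\flat=M_i\,y^\flat,\qquad y_{i+1}^\circ=(y_i^\circ)'+\rho M_i. \tag{13}
$$
In particular,
$$
\lambda^\circ=\kappa'+\rho(\mu'+\mu^2). \tag{14}
$$

### Step 2. The multiplier $\lambda$ depends only on the state

By flatness, $\lambda$ is a function of $y,z$ and the jets of $x,w$. Let $J$ be the highest number of time derivatives that occurs, and suppose $J\ge1$.

Since $\partial_{n+J}\lambda=0$, the vector field $\partial/\partial x^{(J)}+\lambda\,\partial/\partial w^{(J)}$ annihilates $\lambda$. In particular $\lambda_{w^{(J)}}\neq0$.

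Put $\kappa_i=w^{(i)}-\lambda x^{(i)}$, so $\kappa_1=\kappa$. The same vector field annihilates $\kappa_J$. Hence $\kappa_J$ is a function of $\lambda$ and the jets with fewer than $J$ derivatives. Equivalently, it is a function of the independent variables
$$
x,y,z,w,\lambda,\qquad x^{(i)},\kappa_i\quad(1\le i<J). \tag{15}
$$

If $J=1$, then $\kappa$ and $\mu$ are functions of $x,y_0,\dots,y_3$, and (13) contradicts (∗).

Let $J\ge2$. The function $\dot\lambda$ involves $w^{(J+1)}$, so it is independent of the variables (15). From $\kappa_{i+1}=\dot\kappa_i+\dot\lambda x^{(i)}$ we find, for $i\ge1$, that $\kappa_{i+1}$ has order at most $n+i$ and
$$
\partial_{n+i}\kappa_{i+1}=(\kappa'+\chi\dot x+i\dot\lambda)s .
$$
Apply $\partial_{n+J-1}$ to the expression for $\kappa_J$ in $\lambda$ and the lower jets. It follows that
$$
g=\kappa'+\chi\dot x+(J-1)\dot\lambda
$$
is a function of the variables (15). By its definition, $g$ has order at most $n+1$, and $\partial_{n+1}g=J\chi s$.

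For $i=J-1,\dots,2$ in turn, the equation $\partial_{n+i}g=0$ reads
$$
g_{x^{(i)}}+\big(g-(J-1-i)\dot\lambda\big)g_{\kappa_{i+1}}=0,
$$
where $g_{\kappa_J}$ means $0$. Independence of $\dot\lambda$ makes both partial derivatives vanish. With $\alpha=g_{\kappa_2}$, the remaining level $i=1$ gives
$$
J\chi=g_{\dot x}+\alpha\big(g-(J-2)\dot\lambda\big). \tag{16}
$$

We have $\rho\mu'=\kappa'-\delta''-\rho'\mu$, and $\delta'',\rho'$ are affine in $\chi$. So (14) has the form
$$
\dot\lambda-\chi\dot x=2\kappa'+c\chi+c_0,
$$
where $c,c_0$ are functions of $z,w,\lambda,\kappa$. Eliminating $\kappa'$ gives
$$
(2J-1)\dot\lambda+(\dot x-c)\chi=2g+c_0 .
$$
Substitute (16) and compare coefficients of $\dot\lambda$. This forces $J>2$ and
$$
\alpha=\frac{J(2J-1)}{(J-2)(\dot x-c)}. \tag{17}
$$
In particular $\alpha$ does not depend on $\kappa_2$. Applying $\partial_{n+1}$ to (16) now gives
$$
0=g_{\dot x\dot x}+2\alpha_{\dot x}\big(g-(J-2)\dot\lambda\big)+2\alpha\chi .
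$$
Substitute (16) once more. The coefficient of $\dot\lambda$ yields $\alpha_{\dot x}=-\alpha^2/J$. Together with (17), this says $2J-1=J-2$, which is impossible.

Hence $\lambda=\lambda(x,y,z,w)$.

### Step 3. Equations for $\lambda$

On functions of the state, the prime is now the vector field
$$
D=\partial_x+z\partial_y+w\partial_z+\lambda\partial_w .
$$
The function $\mu$ is independent of the state, because $\kappa=\dot w-\lambda\dot x$.

Since $\lambda^\circ=\gamma\lambda_y+\delta\lambda_z+\kappa\lambda_w$, equation (14) becomes
$$
2\mu'=-\mu^2+a\mu-e, \tag{18}
$$
where
$$
b=\rho'/\rho,\qquad a=\lambda_w-b,\qquad \rho e=\delta''-\lambda_w\delta'-\lambda_z\delta-\lambda_y\gamma .
$$
Applying $\flat$ to $y_3=\lambda$ gives
$$
\mu''+3\mu\mu'+\mu^3=\lambda_y+\lambda_z\mu+\lambda_w(\mu'+\mu^2). \tag{19}
$$
Eliminate $\mu'$ and $\mu''$ by (18). The result is a polynomial equation in $\mu$ whose coefficients depend on the state, so every coefficient vanishes. The coefficients of $\mu^2$ and $\mu$ are
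$$
\tfrac34a-\tfrac12\lambda_w,\qquad \tfrac12a'+\tfrac14a^2-\tfrac12a\lambda_w-\lambda_z-e .
$$
Therefore
$$
\lambda_w=3b,\qquad a=2b,\qquad e=b'-2b^2-\lambda_z. \tag{20}
$$

Let $Lf=f'''-\lambda_wf''-\lambda_zf'-\lambda_yf$. From $\gamma'=\delta-\rho$ and (20),
$$
L\gamma=\rho e-(\rho''-\lambda_w\rho'-\lambda_z\rho)=0. \tag{21}
$$
Since all coefficients of the polynomial vanish, *every* solution of (18) solves (19). Taking $\mu=2f'/f$ gives
$$
f''-bf'+\tfrac14ef=0\quad\Longrightarrow\quad L(f^2)=0. \tag{22}
$$
Lemma 6, proved in the next section, shows that these equations force $\lambda=0$.

### Step 4. Descent

With $\lambda=0$ we have $w'=0$, $\mu=\dot w/(\nu w^2)$ and $2\mu'=-\mu^2$. The shift in (10) is $\Delta=-2/\mu\in\mathcal A$, and $\Delta'=-1$. Hence
$$
\tilde x'=\tilde y'=\tilde z'=w'=0 .
$$
The state of $X_{-\nu}$ therefore has order at most $n-1$. ∎

## 6. The multiplier vanishes

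**Lemma 6.** *In the situation of Step 3, with $\nu\notin\{-1,0,\frac12\}$, equations (20)–(22) imply $\lambda=0$.*

We work on the four-dimensional state space, with $z,w,\rho\ne0$. The coordinates below come from the classical Wünschmann–Cartan–Chern geometry of third-order equations, but no result of that theory is needed.

*Proof.* **A polynomial coordinate.** Choose independent first integrals $\xi=(\xi_1,\xi_2,\xi_3)$ of $D$. Since $\rho'=b\rho$, the second-order equation in (22) has solutions $f_1,f_2$ with Wronskian $\rho$. Put $N=f_1^2$ and $p=f_2/f_1$. Then $Np'=\rho$, and $(\xi,p)$ are coordinates in which $D=p'\partial_p$.

By (22), the solutions of $Lf=0$ are spanned by $N,Np,Np^2$ over the functions of $\xi$. The derivatives $\partial y/\partial\xi_i$ at fixed $x$ form another basis of these solutions. With (21), this gives
$$
\theta_0:=dy-z\,dx=N\omega,\qquad \gamma=N\phi .
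$$
Here $\omega=\omega_0+p\omega_1+p^2\omega_2$ for a coframe $\omega_0,\omega_1,\omega_2$ on $\xi$-space, and $\phi$ is a polynomial in $p$ of degree at most $2$.

Let $\mathcal O$ be the ring of polynomials in $p$ with coefficients smooth in $\xi$. We say that a form or vector field is *over* a ring if its components in the coordinates $(\xi,p)$ belong to that ring. The forms $dp,\omega,\omega_p,\omega_{pp}$ are a basis over $\mathcal O$.

Let $\Gamma=\rho p'\partial_w$, with $\partial_w$ taken in the original coordinates. The successive Lie derivatives of $\theta_0$ along $D$ are $\theta_1=dz-w\,dx$ and $dw-\lambda\,dx$. Hence
$$
\omega(\Gamma)=\omega_p(\Gamma)=0,\qquad \omega_{pp}(\Gamma)=1. \tag{23}
$$
So the $\xi$-components of $\Gamma$ lie in $\mathcal O$. The equation $\mathcal L_\Gamma\theta_0=0$ reads
$$
(\Gamma N/N)\,\omega+(\Gamma p)\,\omega_p+\iota_\Gamma d_\xi\omega=0 .
$$
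Thus $\Gamma p$ and $\Gamma N/N$ also lie in $\mathcal O$. Consequently
$$
\psi:=z(p')^2=\Gamma\gamma/N=\Gamma\phi+\phi\,\Gamma N/N\in\mathcal O .
$$

A constant unimodular change of $(f_1,f_2)$ applies a Möbius transformation to $p$ and divides $\psi$ by the fourth power of its denominator. Since $\psi$ is polynomial for every such choice, $\deg\psi\le4$.

Put $E=[\Gamma,\partial_p]$. Differentiating (23) in $p$ shows that
$$
\partial_p,\quad \Gamma,\quad E,\quad [E,\partial_p] \tag{24}
$$
is a basis over $\mathcal O$, with $\omega([E,\partial_p])=1$.

**The function $U=\rho/z$ satisfies $U^2\in\mathcal O[1/\psi]$.** Since $x_p^2=z/\psi$, we have
$$
Ex=-x_p\frac{\Gamma\psi}{2\psi},\qquad Ey=z\,Ex,\qquad Ez=\rho+w\,Ex .
$$
The field $Z=E+\frac{\Gamma\psi}{2\psi}\partial_p$ is over $\mathcal O[1/\psi]$, and it satisfies $Zx=Zy=0$ and $Zz=\rho$.

Put $h_1=ZN/N$ and $h_2=Z(p')/p'$. From $\mathcal L_Z\theta_0=-\rho\,dx$ we get $\mathcal L_Z\omega+h_1\omega=-p'dx$. Applying $\mathcal L_Z-h_2$ gives
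$$
\mathcal L_Z^2\omega+(h_1-h_2)\mathcal L_Z\omega+(Zh_1-h_1h_2)\omega=0 .
$$
Evaluate this first on $\partial_p$, where $\omega=0$ and $\mathcal L_Z\omega=-1$, and then on $[E,\partial_p]$. It follows that $h_1-h_2$ and $Zh_1-h_1h_2$ lie in $\mathcal O[1/\psi]$.

Also $Z\psi/\psi=U+2h_2$. So $a_i=h_i+U/2$ lies in $\mathcal O[1/\psi]$ for $i=1,2$. Finally $ZU=U(h_1+h_2-U)$, which gives
$$
Zh_1-h_1h_2=Za_1-a_1a_2+\tfrac34U^2 .
$$
This proves the claim.

**Two rational functions.** Put $K=z/w^2$ and $A=w^2/\rho$. The definitions give
$$
K=\frac{\psi}{\phi^2U^2}=\frac{\phi^2}{\psi A^2},\qquad A^2=\frac{U^2\phi^4}{\psi^2}. \tag{25}
$$
Since $\phi\partial_p=(zw/\rho)D$, we have $\phi z_p/z=A$ and $\phi w_p/w=\nu A-1$. Hence
$$
\phi\,K_p/K=(1-2\nu)A+2. \tag{26}
$$
By (25), $K$ is rational in $p$. As $\nu\ne\frac12$, so is $A$.

Identities between rational functions extend to complex $p$. After shrinking the domain of $\xi$, all zeros and poles depend smoothly on $\xi$ and have constant multiplicities.

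Suppose that $A$ is not constant in $p$. After a Möbius change, we may assume that $\infty$ is neither a zero nor a pole of $A$, and that $\deg\phi=2$.

Let $p_0(\xi)$ be a pole of $A$. By (26), this pole is simple, $\phi(p_0)\neq0$, and $K$ has a zero or a pole at $p_0$.

**$K$ cannot vanish at $p_0$.** Put
$$
\alpha=dz/z,\qquad \beta=dw/w,\qquad \pi=\nu\alpha-\beta .
$$
The form $\pi$ is closed, with $\pi(\partial_p)=1/\phi$ and $\pi(\Gamma)=-\psi/\phi$. Closedness determines its values on the brackets in (24). So $\pi$ is over $\mathcal O[1/\phi]$, and is regular at $p_0$.

Moreover $(1-2\nu)\alpha=dK/K-2\pi$. Writing $S=p-p_0(\xi)$, we see that $\alpha$ is a nonzero constant multiple of $dS/S$ plus a regular form. The form $\beta$ has at most a simple pole.

Set $\hat\omega=\theta_0/(zw)=\omega/\phi$. From $\theta_1=\mathcal L_D(\gamma\hat\omega)$ we obtain
$$
\vartheta:=\theta_1/w^2-(\nu+1)\hat\omega=(\phi\,\hat\omega_p-\hat\omega)/A .
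$$
Thus $\vartheta$ is regular and vanishes at $S=0$.

Direct differentiation in $(x,y,z,w)$ gives
$$
d\hat\omega=\alpha\wedge\frac{\theta_1}{w^2}-(\alpha+\beta)\wedge\hat\omega,\qquad
d\Big(\frac{\theta_1}{w^2}\Big)=K\alpha\wedge\beta-\beta\wedge\frac{\theta_1}{w^2}.
$$
Combining these,
$$
d\vartheta+\big(\beta+(\nu+1)\alpha\big)\wedge\vartheta+K\alpha\wedge\pi=-\nu(\nu+1)\,\alpha\wedge\hat\omega .
$$
If $K$ vanished at $p_0$, the left side would be regular there. The right side has a pole, because $\nu(\nu+1)\ne0$ and $dS\wedge\omega\ne0$. This proves the claim.

**Counting zeros and poles.** So $K$ has a pole at $p_0$. By (25), $p_0$ is a root of $\psi$ of multiplicity at least $3$. Since $\deg\psi\le4$, the function $A$ has exactly one pole. That pole is simple, so $A$ has exactly one zero, also simple.

This zero is a root of $\phi$. Otherwise $K$ would have a pole there by (25), contradicting (26). It is not a double root of $\phi$, because at a double root (26) gives $(1-2\nu)A=-2$.

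Hence $\phi$ has two distinct roots, both different from $p_0$. At most one of them is a root of $\psi$. At the other, $U^2$ is regular, so (25) shows that $A$ vanishes to order at least $2$. This is a contradiction.

**Conclusion.** We have shown that $A'=0$, so $b=2\lambda/w$. By (20), $w\lambda_w=6\lambda$. Therefore
$$
\nu-1/A=z\lambda/w^2=C(x,y,z)\,w^4
$$
for some function $C$. Applying $D$ gives
$$
0=w^4(C_x+zC_y+wC_z)+4C^2w^9/z .
$$
The coefficient of $w^9$ shows that $C=0$, and so $\lambda=0$. ∎

## 7. Proof of Theorem 2

**Part (b).** If $2\nu\notin\mathbb Z$, the maps $\nu\mapsto-\nu$ and $\nu\mapsto-1-\nu$ never lead to $-1$, $0$ or $\frac12$. If $P_\nu\cong X_\nu$ were flat, Proposition 5 would lower a nonnegative order indefinitely. So $P_\nu$ is not flat.

**Part (a).** Flatness and the upper bound were proved in Section 4. Let $\nu\ge1$ be an integer. Let $\eta$ be any flat output of $P_\nu$, of input order $q$, and let $n$ be the order of $(x,y,z)$ with respect to $\eta$.

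*First, $n\ge2\nu+1$.* By (11), the state of $X_\nu$ or of $X_{-1-\nu}$ has order at most $n$. Proposition 5 moves between adjacent entries of the sequence
$$
-1,\ 1,\ -2,\ 2,\ -3,\ 3,\ \dots
$$
It applies at every entry except $-1$, and it strictly lowers the order. So it reaches $X_{-1}$, and this takes at least $2\nu-1$ steps.

The state of $X_{-1}$ has order at least $2$. Otherwise its four independent entries would be coordinates on $(\eta,\dot\eta)$-space, and their gradients in $\dot\eta$ would have rank two. But (12) bounds this rank by one: either the gradients of $x,y,z$ all vanish, or all four entries belong to $\mathcal A$. Thus $n\ge2\nu+1$.

*Second, $n\le q+2$.* Let $\Omega$ be the span of the differentials of $x,y,z,u,v,\dots,u^{(q)},v^{(q)}$. It has dimension $2q+5$. Put
$$
F_i=\operatorname{span}\{d\eta,\dots,d\eta^{(i)}\},\qquad e_i=\dim(\Omega+F_i)-\dim(\Omega+F_{i-1})\quad(i\ge1).
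$$
The $e_i$ are the ranks in the structure algorithm for the prolonged system with output $\eta$. They are nondecreasing [6, 18]; here is a short proof.

The number $e_i$ is the dimension of the space of vectors $W\eta^{(i)}$, where $W$ ranges over the formal vector fields annihilating $\Omega+F_{i-1}$. Put $\mathbf u=(u,v)^{(q+1)}$. Given such a $W$, define $W^+$ to annihilate $\Omega$ and $d\mathbf u$, and set
$$
W^+\mathbf u^{(j+1)}=\tfrac{d}{dt}\big(W^+\mathbf u^{(j)}\big)+W\mathbf u^{(j)} .
$$
Then $W^+\dot g=\frac d{dt}(W^+g)+Wg$ for every function $g$. Hence $W^+$ annihilates $\Omega+F_i$, and $W^+\eta^{(i+1)}=W\eta^{(i)}$. This gives $e_{i+1}\ge e_i$.

It follows that the increments
$$
\dim(\Omega\cap F_i)-\dim(\Omega\cap F_{i-1})=2-e_i
$$
are nonincreasing. The pair $(u,v)$ has order $n+1$, so the least $i$ with $\Omega\subset F_i$ is $n+q+1$. All increments up to that index are therefore positive. Since $F_0\subset\Omega$,
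$$
2q+5\ge2+(n+q+1),
$$
which is $n\le q+2$.

The two inequalities give $q\ge2\nu-1$. ∎
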